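\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\Lie}{\mathsf{L}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\bg}{\hat g}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\en}{\mathsf{e}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{Global stability of Witten's bubble of nothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Witten's bubble of nothing is the spacetime into which the Kaluza--Klein vacuum $\R^{1+3}\times\Sph^1$ decays semiclassically. This paper proves that it is globally nonlinearly stable as a solution of the five-dimensional vacuum Einstein equations. No symmetry is assumed, and the perturbation may carry mass of either sign. Each perturbed spacetime is causally geodesically complete and converges to the bubble, but its future null infinity is incomplete. Thus the completeness of null infinity, which weak cosmic censorship predicts for generic asymptotically flat data, fails on an open set of asymptotically Kaluza--Klein vacuum data.
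\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be the plane, with polar coordinates $x\geq0$ and $\theta\in\R/2\pi\mathbb Z$. Put $\rho=\cosh x$ and $b=\tanh x$, and let $\sigma$ be the unit round metric on $\Sph^2$. On $\R_\tau\times\Sigma\times\Sph^2$ the metric
\begin{equation}\label{eq:bubble}
\bg=k+\rho^2\left(-\di\tau^2+\cosh^2\tau\,\sigma\right),\qquad k=\rho^2\di x^2+b^2\di\theta^2,
\end{equation}
is smooth and Ricci flat. This is the \emph{bubble of nothing} \cite{Witten}. For large $\rho$ it approaches $\R^{1+3}\times\Sph^1$, with Minkowski time $\rho\sinh\tau$ and radius $\rho\cosh\tau$. The circle closes off at $x=0$, on a sphere of radius $\cosh\tau$ that accelerates outwards for ever.

Two arguments have been made against the stability of compact extra dimensions. Penrose \cite{Penrose} argued that small classical perturbations create singularities. Andersson, Blue, Wyatt and Yau \cite{ABWY} disproved this for supersymmetric compactifications of $\R^{1+n}$ with $n\geq9$, and Huneau, Stingo and Wyatt \cite{HSW} disproved it for $\R^{1+3}\times\Sph^1$. Witten argued instead that $\R^{1+3}\times\Sph^1$ tunnels to the slice $\{\tau=0\}$ of \eqref{eq:bubble}, and that the classical evolution then consumes all of space. The second half of his argument rests on one highly symmetric solution. A perturbed bubble might recollapse, form a black hole, or become singular. We prove that none of this happens.

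The statement requires some notation. Let $\tilde k=\rho^{-2}k$, and let $D$ be the Levi-Civita connection of $\tilde k+\sigma$. We describe fields by their components in frames orthonormal for $\rho^{-2}\bg$. Such a frame consists of $\partial_\tau$, a $\tilde k$-orthonormal frame on $\Sigma$, and $(\cosh\tau)^{-1}$ times a $\sigma$-orthonormal frame on $\Sph^2$. \emph{Symmetric $2$-tensors are first multiplied by $\rho^{-2}$}, so that their components are those in a $\bg$-orthonormal frame. Each field thereby becomes a $\tau$-dependent section of a fixed Euclidean bundle over $\Sigma\times\Sph^2$, on which $D$ and $\dot{}=\partial_\tau$ act. Define
\begin{equation}\label{eq:norms}
\|u\|_{H^j_a}^2=\sum_{i\leq j}\int\rho^{2a}|D^iu|^2\,b\,\di x\,\di\theta\,\di\mu_\sigma,
\qquad
\|u(\tau)\|_j=\sum_{i\leq j}\|\partial_\tau^iu(\tau)\|_{H^{j-i}_a}.
\end{equation}
For fields on $\Sigma$ we use the same notation and omit the integral over $\Sph^2$. The slice $\{\tau=0\}$ of \eqref{eq:bubble} is totally geodesic, with metric $\hat\gamma=k+\rho^2\sigma$.

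\begin{theorem}\label{thm:main}
There are $a\in(0,1)$, $c_0>0$, $N\in\mathbb N$ and $\epsilon_0>0$ with the following property. Let $(\Sigma\times\Sph^2,\gamma,\kappa)$ solve the vacuum constraint equations, and suppose
\begin{equation}\label{eq:small}
\epsilon:=\|\gamma-\hat\gamma\|_{H^{N+1}_a}+\|\rho\kappa\|_{H^N_a}\leq\epsilon_0 .
\end{equation}
Then the maximal future development of these data is $([0,\infty)\times\Sigma\times\Sph^2,g)$, where the level sets of $\tau$ are Cauchy surfaces and
\begin{equation}\label{eq:decay}
\sum_{i+j\leq2}|\partial_\tau^iD^j(g-\bg)|\lesssim\epsilon\,\rho^{-a}e^{-c_0\tau}.
\end{equation}
This development is future causally geodesically complete.
\end{theorem}

Time reversal gives the same conclusion to the past. Since $a<1$, the data may have a $1/\rho$ tail, and in particular a nonzero mass. Section \ref{sec:data} gives examples with mass of either sign and examples without symmetry.

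Christodoulou \cite{Christodoulou} formulated the completeness of null infinity without using a conformal boundary. In the present setting his condition is as follows. Let $B_X=\{\tau=0,\ x\leq X\}$. The future boundary of the domain of dependence of $B_X$ is generated by null geodesics starting on $\partial B_X$. Parametrise them affinely, so that the initial tangent has unit component along the normal to $\{\tau=0\}$. Fix $X_0$, and consider the parts of these generators that lie in $J^+(B_{X_0})$. Future null infinity is complete if their affine lengths tend to infinity with $X$. In $\R^{1+3}\times\Sph^1$, for a ball of radius $R$, these lengths are $R/2+O(1)$.

\begin{theorem}\label{thm:scri}
For every spacetime in theorem \ref{thm:main} and every $X_0$, these affine lengths are bounded uniformly in $X$. In particular, future null infinity is incomplete.
\end{theorem}

The hypothesis \eqref{eq:small} defines a neighbourhood in the space of vacuum data. Hence the five-dimensional, asymptotically Kaluza--Klein analogue of Christodoulou's weak cosmic censorship conjecture is false. No singularity is involved: distant observers are reached by the bubble at a bounded retarded time.

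The results have some limitations. The rates in \eqref{eq:decay} are not sharp. The derivative $D$ includes $\rho\partial_\theta$, so the $\theta$-dependent part of the data must decay at a high polynomial rate. We treat a single compact circle, and make no claim about products of the bubble with a further internal manifold.

The proof has three ingredients. The first is that derivatives along the expanding sphere carry a factor $e^{-\tau}$. At late times the linearised equations therefore reduce, at each point of $\Sph^2$, to an autonomous problem on $\R\times\Sigma$. We prove that solutions of this model problem decay up to a diffeomorphism. The main step is a positivity inequality, lemma \ref{lem:positive}, for the $\theta$-dependent perturbations of $k$.

The second ingredient is a gauge that follows the bubble. A fixed displacement of the bubble has components of size $e^\tau$, so the coordinates have to be corrected as the solution evolves. We read the displacement off from the metric by inverting the Killing operator on $\Sigma$, and feed it back through a gauge source. The source is nonlocal on $\Sigma$, but the reduced equations remain hyperbolic. Infinitesimal diffeomorphisms then satisfy a damped, massive wave equation.

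The third ingredient is a crude top-order energy estimate, whose exponential growth rate does not depend on the number of derivatives. Interpolation against it makes every loss of derivatives in the model problem harmless.

\subsection*{Background and Previous Work.}
In the terminology of \cite{ABWY}, $\R^{1+3}\times\Sph^1$ is the simplest spacetime with a supersymmetric compactification. The bubble has the same asymptotics, but it induces the antiperiodic spin structure on the circle, so the positive mass theorem of \cite{Dai} does not apply to it. Brill and Horowitz \cite{BH} found related data of negative mass. The evolution of symmetric bubbles was studied in \cite{CJ} and, numerically, in \cite{SL}. Linear stability was discussed at a physical level of rigour in \cite{AFHS}.

Earlier rigorous results concern scalar fields on the fixed background \eqref{eq:bubble}. Bachelot \cite{Bachelot} developed the linear scattering theory. Gautam \cite{Gautam} recently proved small data global existence for semilinear wave equations with a null condition, as a first step towards the problem solved here. We use his coordinates $(\tau,x)$, and the confinement of $\theta$-dependent waves that he exploits appears below as lemma \ref{lem:poincare}.

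Several of our techniques have precedents. Gauge sources adapted to an expanding background were used by Ringstr\"om \cite{Ringstrom} and by Hintz and Vasy \cite{HV}. The local part of our source is of the damped harmonic type \cite{LS}. Interpolation against a top-order estimate with a derivative-independent rate is used in the stability theory of big bang singularities \cite{RS}. The orthogonal gauge in lemma \ref{lem:positive} is familiar from warped compactifications \cite{DT}, and is related to the variables of \cite{KI} for black holes.

\subsection*{Outline of Paper.}
Section \ref{sec:prelim} describes the geometry and derives the model equations. Section \ref{sec:sobolev} proves the weighted inequalities and defines the gauge. Section \ref{sec:energy} proves decay for the model problem. Theorems \ref{thm:main} and \ref{thm:scri} are proved in section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

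\subsection{The surface $\Sigma$}
The operators $\nabla$, $\Delta$, $\Div$ and $*$ on $\Sigma$, and the dot product, refer to $k$. We write $\Lie$ for the Lie derivative. Put $w=\rho^{-2}$ and $\ell=\log\rho$, and let $s$ be arclength from the tip, so that $\partial_s=\rho^{-1}\partial_x$. Then $\rho_s=b$, $b_s=\rho^{-3}$ and $b^2=1-w$. The Gauss curvature of $k$ is $3w^2$, and
\begin{equation}\label{eq:ell}
\nabla^2\ell=w^2k-\di\ell\otimes\di\ell,\qquad|\nabla\ell|^2=w(1-w),\qquad\Div(\rho^3\nabla\ell)=2w\rho^3 .
\end{equation}
We use the $k$-orthonormal frame $e_1=\partial_s$, $e_2=b^{-1}\partial_\theta$.

The conformal metric is $\tilde k=\di x^2+f^2\di\theta^2$, with $f=b/\rho$. Its curvature is bounded with all derivatives, and $|f|+|f_x|\lesssim\rho^{-1}$. Every field on $\Sigma$ splits as $u=u^0+u^\perp$, where $u^0$ is the average of $u$ under the flow of $\partial_\theta$.

\subsection{Nearby initial data}\label{sec:data}
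This subsection is not used in the proofs. It shows that \eqref{eq:small} admits many time-symmetric data, that is, scalar-flat metrics $\gamma$ with $\kappa=0$.

The metrics $U^{-1}\di r^2+U\di\theta^2+r^2\sigma$ with $U=1-2m/r-q/r^2$ are scalar flat \cite{BH}. They are smooth if $U'=2$ at the largest zero of $U$. This condition defines a curve through $(m,q)=(0,1)$ on which $m$ takes both signs. After a rescaling of $r$, these metrics differ from $\hat\gamma$ by $O(|m|/\rho)$ with all $D$-derivatives.

For data without symmetry, take $a<a'<1$ and note that
\[
\Delta_{\hat\gamma}\rho^{-a'}=-a'\rho^{-2-a'}\big(1-a'+(1+a')w\big)<0 .
\]
Using this barrier, any small compactly supported perturbation of $\hat\gamma$ can be made scalar flat by a conformal factor $1+O(\rho^{-a'})$. Elliptic estimates in the charts of section \ref{sec:sobolev} then give \eqref{eq:small}.

\subsection{The late-time model}
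Replacing the global slicing of de Sitter space in \eqref{eq:bubble} by the flat slicing gives the Ricci-flat metric
\[
\bg_0=k+\rho^2\left(-\di\tau^2+e^{2\tau}|\di y|^2\right)\qquad\text{on }\R\times\Sigma\times\R^2 .
\]
Components are defined as before, with $e^\tau$ in place of $\cosh\tau$. Let $z$ denote a point of $\Sigma$. A $y$-independent perturbation $h$ of $\bg_0$ is the first-order part of
\begin{multline}\label{eq:param}
-\rho^2e^{2A}\di\tau^2+(k+h_\Sigma)(\di z+\beta\,\di\tau,\di z+\beta\,\di\tau)\\
+\rho^2e^{2\tau+2B}(I+\psi)(\di y+e^{-\tau}\omega,\di y+e^{-\tau}\omega).
\end{multline}
Here $A$ and $B$ are functions, $\beta$ is a vector field on $\Sigma$, and $\psi$ is a trace-free symmetric $2\times2$ matrix. The $1$-form $\omega=\omega_\tau\di\tau+\omega_\Sigma$ takes values in $\R^2$. Up to constant factors these are the components of $h$.

Let $\zeta=\alpha\partial_\tau+\eta+e^{-\tau}\upsilon\cdot\partial_y$ be independent of $y$, with $\eta$ tangent to $\Sigma$. The tensor $\Lie_\zeta\bg_0$ has
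\begin{equation}\label{eq:puregauge}
\begin{gathered}
A=\dot\alpha+\eta(\ell),\qquad B=\alpha+\eta(\ell),\qquad\beta=\dot\eta-\rho^2\nabla\alpha,\\
h_\Sigma=\Lie_\eta k,\qquad\omega_\Sigma=\di\upsilon,\qquad\omega_\tau=\dot\upsilon-\upsilon,\qquad\psi=0 .
\end{gathered}
\end{equation}
Here and in the model equations, $\di$ is the exterior derivative on $\Sigma$.

\begin{definition}
For a symmetric $2$-tensor $h$ on $\Sigma$, let $\delta\Ric(h)$ and $\delta\Gamma(h)$ be the variations of the Ricci tensor and the Christoffel symbols of $k$. Define
\[
(\mL h)_{ij}=2\rho^2\left(\delta\Ric(h)_{ij}+3\,\delta\Gamma(h)^m_{ij}\nabla_m\ell\right).
\]
\end{definition}

\begin{lemma}[The model equations]\label{lem:model}
Let $F$ be $2\rho^2$ times the linearisation at $\bg_0$ of the Ricci tensor, applied to $h$. Let $F_\psi$, $F_\omega$ and $F_\Sigma$ be the components of $F$ that correspond to $\psi$, $\omega_\Sigma$ and $h_\Sigma$. Put
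\[
E=\dot\omega_\Sigma-\omega_\Sigma-\di\omega_\tau,\qquad u=\rho^2*\di\omega_\Sigma,\qquad Z=\dot\beta+2\beta+\rho^2\nabla(A+2B).
\]
Then
\begin{align}
\ddot\psi+2\dot\psi-\rho^{-1}\Div(\rho^3\nabla\psi)&=F_\psi,\label{eq:tensor}\\
\dot E+3E-\rho^{-3}*\di(\rho^3u)&=F_\omega,\label{eq:vector}\\
\ddot h_\Sigma+2\dot h_\Sigma+\mL h_\Sigma&=\Lie_Zk+F_\Sigma.\label{eq:scalar}
\end{align}
If $B=0$, then $A+\rho^{-1}\Div(\rho\beta)$ is a linear combination, with bounded coefficients, of the components of $F$, $\dot h_\Sigma$ and $D^{j}h_\Sigma$ for $j\leq2$.
\end{lemma}

\begin{proof}
By the $O(2)$ symmetry in $y$, the fields $\psi$, $\omega$ and $(A,B,\beta,h_\Sigma)$ decouple. Let $r=\rho e^{\tau+B}$. The trace-free $yy$ part of the linearised Ricci tensor is $-\frac12\Box_{\bg_0}\psi$, which gives \eqref{eq:tensor}.

Let $\mathcal F$ be the field strength of $e^{-\tau}\omega$ on $\R\times\Sigma$. The mixed components of the linearised Ricci tensor, with a unit vector in the $y$ slot, are $-\frac12r^{-3}\nabla^\nu(r^4\mathcal F_{\nu\mu})$, where the divergence is that of $-\rho^2\di\tau^2+k$. We have $\mathcal F(\partial_\tau,\cdot)=e^{-\tau}E$ and $*\mathcal F|_\Sigma=e^{-\tau}\rho^{-2}u$. The components along $\Sigma$ give \eqref{eq:vector}.

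Now let $\psi=\omega=0$, and let $n=\rho e^A$ be the lapse. The second fundamental form of the $\tau$-slices has $\Sigma$-block $\mathsf k=(\dot h_\Sigma-\Lie_\beta k)/2\rho$ to first order. In the $y$ directions it has the double eigenvalue $\mathsf k_y=n^{-1}(\partial_\tau-\beta)\log r$. In the background, $\mathsf k=0$ and $\mathsf k_y=1/\rho$. To first order, the $\Sigma$-block of the spacetime Ricci tensor is therefore
\[
\rho^{-1}(\dot{\mathsf k}+2\mathsf k)+\Ric[k+h_\Sigma]-n^{-1}\nabla^2n-2r^{-1}\nabla^2r ,
\]
where the Hessians are those of $k+h_\Sigma$. With $S=A+2B$, the last two terms have first variation
\[
3\,\delta\Gamma^m\nabla_m\ell-\big(\nabla^2S+\di\ell\otimes\di S+\di S\otimes\di\ell\big)
=3\,\delta\Gamma^m\nabla_m\ell-\tfrac12\rho^{-2}\Lie_{\rho^2\nabla S}k .
\]
This proves \eqref{eq:scalar}.

Finally, twice the normal-normal component of the Einstein tensor equals the scalar curvature of the slice, plus $2\mathsf k_y^2+4\mathsf k_y\tr\mathsf k$, plus terms quadratic in $\mathsf k$. If $B=0$, the terms in its variation that do not contain $h_\Sigma$ are $-4\rho^{-2}(A+\beta(\ell)+\Div\beta)$.
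\end{proof}

Applying \eqref{eq:scalar} to \eqref{eq:puregauge}, with $\zeta=\eta$ independent of $\tau$, gives
\begin{equation}\label{eq:Lgauge}
\mL(\Lie_\eta k)=\Lie_{3\rho^2\nabla(\eta(\ell))}k .
\end{equation}

\section{Sobolev and Korn estimates}\label{sec:sobolev}

\subsection{Weighted inequalities}
The circles of $\tilde k$ collapse as $x\to\infty$, but they can be unwrapped. Near $x=x_0\geq2$, use the coordinates $(x-x_0,f(x_0)\theta)$ on the universal cover of the annulus. On a box of fixed size the metric $\tilde k$ is uniformly controlled with all derivatives. Lebesgue measure on the box is comparable to $b\,\di x\,\di\theta$ on the annulus, and $\rho$ is comparable to a constant.

Summing over these charts shows that the usual Sobolev, Moser, interpolation and interior elliptic estimates hold in the spaces $H^j_a$. In particular $|u|\lesssim\rho^{-a}\|u\|_{H^3_a}$ on $\Sigma\times\Sph^2$. Compactly supported fields are dense, which justifies the integrations by parts below. Interpolating also in time, on an interval $I$ of unit length, gives
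\begin{equation}\label{eq:interp}
\sup_I\|u\|_j\lesssim\Big(\sup_I\|u\|_0\Big)^{1-j/n}\Big(\sup_I\|u\|_n\Big)^{j/n},\qquad0\leq j\leq n .
\end{equation}

\begin{lemma}[Confinement]\label{lem:poincare}
For all $a$ and $j$, $\|u^\perp\|_{H^j_{a+1}}\lesssim\|u^\perp\|_{H^{j+1}_a}$.
\end{lemma}

\begin{proof}
Each $D^iu^\perp$ has zero average. Apply Wirtinger's inequality on each circle, together with $|\Lie_{\partial_\theta}v|\lesssim\rho^{-1}(|Dv|+|v|)$.
\end{proof}

For $0<a<1$ the Killing field $\partial_\theta$ belongs to $H^j_a$ for all $j$. Let $\pi(\eta)\partial_\theta$ be the $H^0_a$-orthogonal projection of a vector field $\eta$ onto it.

\begin{lemma}[Korn inequality]\label{lem:korn}
Let $0<a<1$. For functions $\upsilon$ and vector fields $\eta$ in $H^1_a(\Sigma)$,
\[
\|\upsilon\|_{H^1_a}\lesssim\|\di\upsilon\|_{H^0_a},\qquad
\|\eta-\pi(\eta)\partial_\theta\|_{H^1_a}\lesssim\|\Lie_\eta k\|_{H^0_a}.
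\]
If $\eta=\eta^\perp$, then also $\|\eta\|_{H^1_1}\lesssim\|\Lie_\eta k\|_{H^0_1}$. There are linear maps $\mG_1$ and $\mG_2$, bounded from $H^j_a$ to $H^{j+1}_a$ for every $j$, such that
\[
\mG_1\di\upsilon=\upsilon,\qquad\mG_2\Lie_\eta k=\eta-\pi(\eta)\partial_\theta .
\]
\end{lemma}

\begin{proof}
We have $\rho^{-2}\Lie_\eta k=\Lie_\eta\tilde k+2\eta(\ell)\tilde k$. Integration by parts gives, for any weight,
\begin{equation}\label{eq:korn1}
\|\eta\|_{H^1_a}\lesssim\|\Lie_\eta k\|_{H^0_a}+\|\eta\|_{H^0_a}.
\end{equation}
Suppose that $\eta$ is supported in $\{x\geq X\}$, with $X$ large. If $\eta=\eta^\perp$, lemma \ref{lem:poincare} allows the last term to be absorbed, for any weight. If $\eta=\eta^x\partial_x+\eta^\theta\partial_\theta$ is invariant, then $\Lie_\eta k$ has components $2\rho^{-1}\partial_x(\rho\eta^x)$ and $f\partial_x\eta^\theta$. Up to small errors these are $2(\partial_x+1)\eta^x$ and $(\partial_x+1)(f\eta^\theta)$. They control $\|\eta\|_{H^0_a}$ because $a\neq1$.

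After a cutoff, the last term in \eqref{eq:korn1} can therefore be replaced by a norm over a compact set. By Rellich's theorem, the inequality holds modulo the Killing fields of $k$. These are the multiples of $\partial_\theta$, since the curvature of $k$ is a strictly monotone function of $x$. The argument for $\upsilon$ is the same. It uses $a\neq0$, and the fact that nonzero constants are not in $H^0_a$.

Let $\mG_2h$ minimise $\|h-\Lie_\eta k\|_{H^0_a}$ subject to $\pi(\eta)=0$, and define $\mG_1$ similarly. The minimisers solve uniformly strongly elliptic systems, and interior estimates give the higher bounds.
\end{proof}

\subsection{The gauge}
Let $h$ be a perturbation of $\bg$ or of $\bg_0$, and name its components $A,B,\beta,h_\Sigma,\omega,\psi$ as in \eqref{eq:param}. We write a vector field as a triple: its $\partial_\tau$ component, its $\Sigma$ part, and its components along $\Sph^2$ or $\R^2$. The maps $\mG_1$ and $\mG_2$ act on each copy of $\Sigma$.

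\begin{definition}[The comoving wave gauge]\label{def:gauge}
For a constant $\Lambda\geq1$, put
\begin{align*}
\mG h&=\big(B-(\mG_2h_\Sigma)(\ell),\ \mG_2h_\Sigma,\ \mG_1\omega_\Sigma\big),\\
H(h)&=\Lambda\,(A,\beta,\omega_\tau)+\tfrac54\Lambda^2\,\mG h .
\end{align*}
For $g=\bg+h$, define
\[
V^\mu=g^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}[g]-\Gamma^\mu_{\alpha\beta}[\bg]\big)-\rho^{-2}H(h)^\mu .
\]
The gauge condition is $V=0$. The reduced Einstein equations are
\begin{equation}\label{eq:reduced}
2\Ric[g]=\Lie_Vg .
\end{equation}
\end{definition}

In components, $H$ does not depend on $\tau$, contains no derivatives in $\tau$ or along $\Sph^2$, and is bounded on each $H^j_a$. By \eqref{eq:puregauge}, the map $\mG$ recovers the vector field that generates a pure gauge perturbation:
\begin{equation}\label{eq:recover}
\mG(\Lie_\zeta\bg_0)=\zeta-\pi(\eta)\partial_\theta .
\end{equation}

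\section{Energy integrals and inequalities}\label{sec:energy}

All fields in this section are independent of $y$.

\subsection{Damped waves}

\begin{lemma}\label{lem:damped}
Let $Q$ be a symmetric bilinear form on a subspace of a Hilbert space, with $Q(u,u)\geq\lambda\|u\|^2$ for some $\lambda>0$. For a curve $u(\tau)$ in this subspace, put
\[
\en=\tfrac12\big(\|\dot u+u\|^2+\|u\|^2+Q(u,u)\big).
\]
There is a $c_1=c_1(\lambda)>0$ such that
\begin{equation}\label{eq:dampedhyp}
\langle\ddot u+2\dot u,\dot u+u\rangle+Q(u,\dot u+u)\leq\big(J(\tau)+c_1\en^{1/2}\big)\en^{1/2},\qquad J\geq0,
\end{equation}
implies $\en(\tau)^{1/2}\leq e^{-c_1\tau}\en(0)^{1/2}+\int_0^\tau e^{-c_1(\tau-\tau')}J(\tau')\,\di\tau'$.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:dampedhyp} equals $\dot\en+\|\dot u\|^2+Q(u,u)$. Choose $c_1$ so that $\|\dot u\|^2+Q(u,u)\geq3c_1\en$.
\end{proof}

\begin{lemma}[Hardy inequalities]\label{lem:hardy}
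Let $(W,\nu)$ be one of
\[
(\rho^2b,\,0),\qquad(\rho^4/b,\,3),\qquad(1/(\rho^2b),\,0).
\]
Let $u$ be smooth on $[0,\infty)$ with $\int W(u^2+u_x^2)\,\di x<\infty$. In the last two cases assume that $u=O(x^2)$ at $x=0$. Then
\[
Q_W(u,u):=\int_0^\infty W(u_x^2-\nu u^2)\,\di x\geq\int_0^\infty Wu^2\,\di x .
\]
\end{lemma}

\begin{proof}
For a function $Y(x)$, integration by parts gives
\[
0\leq\int W(u_x+Yu)^2\,\di x=\int Wu_x^2\,\di x-\int W\big(W^{-1}(WY)_x-Y^2\big)u^2\,\di x .
\]
In the three cases take $Y=b$, $Y=4b-2/b$ and $Y=-1/b$. The boundary terms vanish. Since $b_x=1-b^2$, the function $W^{-1}(WY)_x-Y^2$ equals $2-b^2$, $4$ and $b^{-2}$ respectively.
\end{proof}

We need these inequalities with a slightly weaker weight. Suppose that
\begin{equation}\label{eq:master}
\ddot u+2\dot u-\nu u-W^{-1}(Wu_x)_x=\Phi .
\end{equation}
Then $v=\rho^{a-1}u$ satisfies the same equation with source
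\[
\rho^{a-1}\Phi+O\big((1-a)(|v_x|+|v|)\big),
\]
because $bW_x/W$ is bounded. If $1-a$ is small, $v$ therefore satisfies \eqref{eq:dampedhyp} in $L^2(W\di x)$, with $Q=Q_W$ and $J\lesssim\|\rho^{a-1}\Phi\|_{L^2(W\di x)}$.

\subsection{Positivity for $\theta$-dependent perturbations of $k$}
Write a symmetric $2$-tensor on $\Sigma$ as $h=\chi+2\phi k$, with $\chi$ trace-free. In this subsection pointwise norms refer to $k$, and integrals are with respect to $\di\mu_k$. The inner product
\begin{equation}\label{eq:ip}
\langle h,h'\rangle=\int\rho\,(h\cdot h'+\tr h\,\tr h')=\int\rho\,(\chi\cdot\chi'+24\phi\phi')
\end{equation}
defines a norm equivalent to that of $H^0_1$. A tensor $h$ is orthogonal to all Lie derivatives of $k$ exactly when $\Div(\rho(\chi+6\phi k))=0$, that is, when
\begin{equation}\label{eq:orth}
\Div\chi=-6\nabla\phi-\chi(\nabla\ell)-6\phi\nabla\ell .
\end{equation}

\begin{lemma}[Positivity]\label{lem:positive}
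On the tensors $h=h^\perp\in H^2_1$ that satisfy \eqref{eq:orth}, the form $Q(h,h')=\langle\mL h,h'\rangle$ is symmetric. There is a $\lambda>0$ such that $Q(h,h)\geq\lambda\langle h,h\rangle$ for all such $h$.
\end{lemma}

\begin{proof}
In two dimensions,
\begin{align*}
\delta\Ric(h)&=\big(-\Delta\phi+\tfrac12\Div\Div\chi\big)k+3w^2\chi,\\
\delta\Gamma(2\phi k)^m\nabla_m\ell&=\di\phi\otimes\di\ell+\di\ell\otimes\di\phi-(\nabla\phi\cdot\nabla\ell)k .
\end{align*}
The tensor $\delta\Gamma(\chi)^m\nabla_m\ell$ has trace $\Div\chi\cdot\nabla\ell$. The identity
\[
\nabla_i\chi_{jm}-\nabla_m\chi_{ij}=k_{ij}(\Div\chi)_m-k_{jm}(\Div\chi)_i
\]
shows that its product with a trace-free tensor $\chi'$ is
\[
P(\chi,\chi')=\tfrac12\chi'\cdot\nabla_{\nabla\ell}\chi-\chi'(\nabla\ell,\Div\chi).
\]
Insert these formulas in \eqref{eq:ip} and integrate by parts. This gives
\begin{multline*}
Q(h,h')=\int\rho^3\Big(6w^2\chi\cdot\chi'+6P(\chi,\chi')+12\chi'(\nabla\phi,\nabla\ell)\\
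+24\nabla\phi\cdot\nabla\phi'+72\phi'\nabla\phi\cdot\nabla\ell-12\nabla\phi'\cdot\Div\chi\Big).
\end{multline*}
Using \eqref{eq:orth} in the last term, we obtain
\begin{multline}\label{eq:Qbilinear}
Q(h,h')=\int\rho^3\Big(6w^2\chi\cdot\chi'+6P(\chi,\chi')+96\nabla\phi\cdot\nabla\phi'\\
+12\chi'(\nabla\phi,\nabla\ell)+12\chi(\nabla\phi',\nabla\ell)+72\nabla\ell\cdot\nabla(\phi\phi')\Big).
\end{multline}
With $\chi_1=\chi(e_1,e_1)$ and $\chi_2=\chi(e_1,e_2)$,
\[
P(\chi,\chi')=-\frac{\ell_s}{b}\Big(\chi_1'\partial_\theta\chi_2-\chi_2'\partial_\theta\chi_1+2b_s(\chi_1\chi_1'+\chi_2\chi_2')\Big).
\]
This is symmetric after integration in $\theta$. Hence $Q$ is symmetric.

Now take $h'=h$, and put
\[
I_1=\int\rho^3\chi(\nabla\phi,\nabla\ell),\qquad I_2=\int\rho^3\phi\,\chi(\nabla\ell,\nabla\ell).
\]
By \eqref{eq:ell}, $\int\rho^3\nabla\ell\cdot\nabla v=-2\int\rho^3wv$ for a function $v$. Also $|\chi(\nabla\ell)|^2=\frac12w(1-w)|\chi|^2$. Together with \eqref{eq:orth}, these give
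\begin{align*}
6\int\rho^3P(\chi,\chi)&=-3\int\rho^3w^2|\chi|^2+36I_1+36I_2,\\
I_1=-\int\phi\Div\big(\rho^3\chi(\nabla\ell)\big)&=-6\int\rho^3w^2\phi^2-I_2 .
\end{align*}
Substituting in \eqref{eq:Qbilinear} yields
\begin{equation}\label{eq:Qquad}
Q(h,h)=\int\rho^3\Big(3w^2|\chi|^2+96|\nabla\phi|^2-(144w+360w^2)\phi^2-24\phi\,\chi(\nabla\ell,\nabla\ell)\Big).
\end{equation}

The last term is controlled by
\[
24|\phi\,\chi(\nabla\ell,\nabla\ell)|\leq12\sqrt2\,w(1-w)|\phi||\chi|\leq2w^2|\chi|^2+36(1-w)^2\phi^2 .
\]
Since $\phi$ has zero average, $\int|\nabla\phi|^2\di\theta\geq(1-w)^{-1}\int\phi^2\di\theta$ on each circle. Moreover,
\[
(1-w)\big(144w+360w^2+36(1-w)^2\big)=36(1+w+9w^2-11w^3)<90
\]
on $[0,1]$. Indeed, the cubic attains its maximum $2.46\ldots$ at $w=(9+\sqrt{114})/33$. Therefore
\begin{equation}\label{eq:Qlower}
Q(h,h)\geq\int\rho^3\big(w^2|\chi|^2+6|\nabla\phi|^2\big),\qquad\int\rho^3\phi^2\leq\int\rho^3|\nabla\phi|^2 .
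\end{equation}

It remains to improve the weight on $\chi$. For a trace-free tensor $Y$, Bochner's identity reads $\int|\nabla Y|^2+6w^2|Y|^2=2\int|\Div Y|^2$. If $Y=Y^\perp$, then
\[
\int|Y|^2\leq\int|\Lie_{\partial_\theta}Y|^2\lesssim\int|\nabla Y|^2+w^3|Y|^2\lesssim\int|\Div Y|^2 .
\]
Apply this to $Y=\rho^{3/2}\chi$, and use \eqref{eq:orth}. We find
\[
\int\rho^3|\chi|^2\lesssim\int\rho^3\big(|\nabla\phi|^2+w|\chi|^2\big).
\]
Since $w\leq\delta+w^2/\delta$ for every $\delta>0$, this and \eqref{eq:Qlower} give $\int\rho^3|h|^2\lesssim Q(h,h)$.
\end{proof}

We now fix two constants. Let $c_1\leq1$ be admissible in lemma \ref{lem:damped} both for the $\lambda$ of lemma \ref{lem:positive} and for $\lambda=1$, and set $c=c_1/2$. Fix $a\in(0,1)$ so close to $1$ that the statement following \eqref{eq:master} holds in all three cases.

\subsection{Decay for the model problem}

\begin{proposition}\label{prop:model}
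There is a $\Lambda\geq1$ with the following property. For every $C_0\geq1$ there are $N_0$ and $C$ such that the following holds for all $T\geq1$. Let $h$ be a $y$-independent perturbation of $\bg_0$ on $[0,T]\times\Sigma$. Let $F$ be as in lemma \ref{lem:model}, and let
\[
G=\rho^2\big(\Div_{\bg_0}h-\tfrac12\operatorname{grad}_{\bg_0}\tr_{\bg_0}h\big)-H(h),
\]
regarded as a vector field. If
\[
\|h(\tau)\|_{N_0}\leq e^{C_0\tau}\qquad\text{and}\qquad\|F(\tau)\|_0+\|G(\tau)\|_0\leq e^{-c\tau}
\]
on $[0,T]$, then $\|h(\tau)\|_0\leq Ce^{-3c\tau/4}$ on $[0,T]$.
\end{proposition}

\begin{proof}
Call a field $v$ \emph{tame} if $\|v(\tau)\|_{N_0-L}\leq Ce^{C_0\tau}$. Call it \emph{negligible} if it is tame and
\[
\|v(\tau)\|_0\leq Ce^{-(c-LC_0/N_0)\tau}.
\]
The number $L$ may increase finitely many times during the proof, but it does not depend on $N_0$ or $C_0$. At the end we choose $N_0$ so that $LC_0/N_0\leq c/4$. The constant $C$ does not depend on $T$ or $h$.

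By \eqref{eq:interp}, derivatives of negligible fields are negligible. By lemma \ref{lem:poincare}, if $v=v^\perp$ is tame or negligible then so is $\rho v$. Such fields can therefore be estimated with the weight $1$ in place of $a$. The fields $F$ and $G$ are negligible. Tameness bounds all the initial energies below.

In steps 1 to 5 we repeatedly replace $h$ by $h-\Lie_\zeta\bg_0$, with $\zeta$ tame, until $h$ is negligible. These replacements leave $F$ unchanged. Step 6 uses $G$ to control the total $\zeta$.

\smallskip\noindent\emph{Step 1: the field $\psi$.}
Equation \eqref{eq:tensor} is \eqref{eq:master} with $(W,\nu)=(\rho^2b,0)$ and the additional term $-f^{-2}\partial_\theta^2\psi$. This term commutes with the weight and contributes nonnegatively to $Q$. The norm of $\rho^{a-1}\psi$ in $L^2(W\di x\,\di\theta)$ is $\|\psi\|_0$. By lemmas \ref{lem:damped} and \ref{lem:hardy}, $\psi$ is negligible.

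\smallskip\noindent\emph{Step 2: the field $\omega$.}
Write $\omega_\Sigma^0=\omega_x\di x+m\,\di\theta$. The function $\upsilon=-\int_x^\infty\omega_x$ is tame, since $a>0$, and subtracting the corresponding gauge term removes $\omega_x$. The $\theta$ component of \eqref{eq:vector} is \eqref{eq:master} for $m$, with $(W,\nu)=(\rho^4/b,3)$ and $\Phi=F^0_\omega(\partial_\theta)$. Regularity at the tip gives $m=O(x^2)$. The norm of $\rho^{a-1}m$ in $L^2(W\di x\,\di\theta)$ is $\|m\,\di\theta\|_0$, and likewise for $\Phi$. Hence $\omega_\Sigma^0$ is negligible.

For the remaining part, apply $\rho^2*\di$ to \eqref{eq:vector}. Since $\rho^2*\di E=\dot u-u$, we get
\[
\ddot u+2\dot u-3u-\rho^2\Div\big(\rho^{-3}\nabla(\rho^3u)\big)=\rho^2*\di F_\omega .
\]
The spatial operator is symmetric in $L^2(\rho\,\di\mu_k)$. On $u^\perp$ its quadratic form satisfies
\[
\int\big(\rho^{-3}|\nabla(\rho^3u^\perp)|^2-3\rho|u^\perp|^2\big)\di\mu_k
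\geq\int\Big(\frac{\rho^2}{b^2}-3\Big)\rho|u^\perp|^2\di\mu_k\geq\int\rho|u^\perp|^2\di\mu_k ,
\]
because $\rho^2/b^2=\rho^4/(\rho^2-1)\geq4$. By lemma \ref{lem:damped}, $u^\perp$ is negligible.

The operator $\Lie_{\partial_\theta}$ has a bounded inverse on fields of zero average. Take $\upsilon=\partial_\theta^{-1}(\omega_\Sigma^\perp(\partial_\theta))$. Cartan's formula gives
\[
\omega_\Sigma^\perp-\di\upsilon=\Lie_{\partial_\theta}^{-1}\big(\iota_{\partial_\theta}\di\omega_\Sigma^\perp\big),
\]
which is negligible. After this subtraction $\omega_\Sigma$ is negligible.

Equation \eqref{eq:vector} now says that $\dot E+3E$ is negligible, and hence so is $E$. Then $\di\omega_\tau$ is negligible, and by lemma \ref{lem:korn} so is $\omega_\tau$.

\smallskip\noindent\emph{Step 3: the field $h_\Sigma^\perp$.}
Choose $\eta=\eta^\perp$ to minimise the norm \eqref{eq:ip} of $h_\Sigma^\perp-\Lie_\eta k$. By lemma \ref{lem:korn} and elliptic regularity, $\eta$ exists and is tame. After subtracting $\Lie_\eta\bg_0$, the tensor $h_\Sigma^\perp$ satisfies \eqref{eq:orth} at all times. Take the inner product of \eqref{eq:scalar} with $\dot h_\Sigma^\perp+h_\Sigma^\perp$. The term $\Lie_Zk$ drops out. By lemmas \ref{lem:positive} and \ref{lem:damped}, $h_\Sigma^\perp$ is negligible.

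\smallskip\noindent\emph{Step 4: the field $h_\Sigma^0$.}
For an invariant symmetric tensor $j$ on $\Sigma$, put
\[
p=\tfrac12j(e_1,e_1),\qquad q=\tfrac12j(e_2,e_2),\qquad\Xi[j]=p-\rho^{-1}\partial_x(\rho^3b\,q).
\]
If $j=\Lie_\eta k$ with $\eta$ invariant, then $p=\rho^{-1}\partial_x(\rho\eta^x)$ and $\rho^3bq=\rho\eta^x$, so $\Xi[j]=0$. If $j$ is smooth at the tip, then $p$ and $q$ are even in $x$ and agree at $x=0$, so $\Xi[j]=O(x^2)$.

We claim that
\begin{equation}\label{eq:XiL}
\Xi[\mL j]=-W^{-1}\partial_x\big(W\partial_x\Xi[j]\big),\qquad W=1/(\rho^2b).
\end{equation}
By \eqref{eq:Lgauge}, neither side changes when a Lie derivative is added to $j$. On $\{x>0\}$ we may therefore assume that $j=2p\,\di s^2$, so that $\Xi[j]=p$. The variation of the Gauss curvature is then $-6w^2p+p_sb_s/b$. The $p$ and $q$ components of $\mL j$ are $\rho^2(b_s/b+3\ell_s)p_s$ and $\rho^2(b_s/b)p_s$. Hence
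\[
\Xi[\mL j]=\rho^2(b_s/b+3\ell_s)p_s-(\rho^2p_s)_s=-p_{xx}+(b+1/b)p_x ,
\]
which is \eqref{eq:XiL}.

Applying $\Xi$ to the invariant part of \eqref{eq:scalar} shows that $\Xi=\Xi[h_\Sigma^0]$ solves \eqref{eq:master} with this $W$, with $\nu=0$, and with $\Phi=\Xi[F_\Sigma^0]$. The norm of $\rho^{a-1}\Xi[j]$ in $H^1(W\di x)$ is bounded by $\|j\|_{H^L_a}$. For large $x$ this is immediate, and near the tip it follows from Sobolev embedding and $\Xi[j]=O(x^2)$. Thus $\|\rho^{a-1}\Xi\|_{L^2(W\di x)}$ decays at the rate of a negligible field.

With $p$ the component of $h_\Sigma^0$, define
\[
\eta^x=\rho^{-1}\int_0^x\rho\,p\,\di x',\qquad\eta^\theta=\int_0^x\frac\rho b\,h_\Sigma^0(e_1,e_2)\,\di x' .
\]
This vector field is regular at the tip by parity, and it is tame because $a<1$. After subtracting $\Lie_\eta\bg_0$, only the component $q$ of $h_\Sigma^0$ remains, and
\[
q=-\frac1{\rho^3b}\int_0^x\rho\,\Xi\,\di x' .
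\]
For large $x$, the map $\rho^{a-2}\Xi\mapsto\rho^aq$ has kernel $O(e^{-(3-a)(x-x')})$. For small $x$, the Cauchy--Schwarz inequality bounds $|q|$ by $\|\rho^{a-1}\Xi\|_{L^2(W\di x)}$. Hence $h_\Sigma^0$ is negligible.

\smallskip\noindent\emph{Step 5: the lapse and shift.}
Subtract $\Lie_{B\partial_\tau}\bg_0$. This sets $B=0$ and does not change $h_\Sigma$, $\omega$ or $\psi$. By \eqref{eq:scalar}, $\Lie_Zk$ is negligible. By lemma \ref{lem:korn}, so is $Z-\pi(Z)\partial_\theta$.

Solve $\ddot\mu+2\dot\mu=\pi(Z)$ with zero initial data, and subtract $\Lie_{\mu(\tau)\partial_\theta}\bg_0$. This changes only $\beta$, and it makes $Z$ negligible. Let $\mathcal D=\rho^{-1}\Div(\rho\beta)$. By the last statement of lemma \ref{lem:model}, $A+\mathcal D$ is negligible. Consequently
\[
\dot\beta+2\beta-\rho^2\nabla\mathcal D\quad\text{is negligible.}
\]
This is a forward parabolic equation. We have $\|\beta\|_0^2=\int\rho^{2a-3}\beta\cdot\beta\,\di\mu_k$, and
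\[
\int\rho^{2a-1}\beta\cdot\nabla\mathcal D\,\di\mu_k
=-\int\rho^{2a-1}\mathcal D\big(\mathcal D-2(1-a)\beta(\ell)\big)\di\mu_k\leq(1-a)^2\|\beta\|_0^2 .
\]
Thus $\frac{\di}{\di\tau}\|\beta\|_0+\|\beta\|_0$ is bounded by the norm of a negligible field. It follows that $\beta$ is negligible, and then so is $A$.

\smallskip\noindent\emph{Step 6: the gauge.}
We have shown that the original $h$ is $\Lie_\zeta\bg_0$ plus a negligible field, with $\zeta$ tame. Since $\bg_0$ is Ricci flat and $G$ is negligible, the field
\[
\rho^2\Box_{\bg_0}\zeta-H(\Lie_\zeta\bg_0)
\]
is negligible. Write $\zeta=\xi+\mu(\tau)\partial_\theta$ with a new function $\mu$, chosen so that the $\Sigma$ part of $\xi$ is annihilated by $\pi$. Let $\alpha$ be the $\partial_\tau$ component of $\xi$.

In components, $\rho^2\Box_{\bg_0}$ is $-\partial_\tau^2+\tilde\Delta$ plus lower-order terms with bounded coefficients, where $\tilde\Delta$ is the connection Laplacian of $\tilde k$. Also $\rho^2\Box_{\bg_0}(\mu\partial_\theta)=-(\ddot\mu+2\dot\mu)\partial_\theta$. By \eqref{eq:puregauge} and \eqref{eq:recover},
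\begin{equation}\label{eq:gaugeeq}
\ddot\xi+\Lambda\dot\xi+\tfrac54\Lambda^2\xi-\tilde\Delta\xi-\Lambda\rho^2\nabla\alpha+\big(\ddot\mu+(\Lambda+2)\dot\mu\big)\partial_\theta=R+R' .
\end{equation}
Here $R'$ is negligible, and
\begin{equation}\label{eq:R}
\|R\|_0\leq C_1\big(\|\dot\xi\|_0+\|D\xi\|_0+\Lambda\|\xi\|_0\big),
\end{equation}
with $C_1$ independent of $\Lambda$.

Apply $\pi$ to the $\Sigma$ part of \eqref{eq:gaugeeq}. The first three terms vanish. Integrating by parts in the next two bounds them by the right side of \eqref{eq:R}, with a larger $C_1$. Hence the term containing $\mu$ can be absorbed into $R+R'$.

Let $v$ be $e^{\Lambda\tau/2}\xi$ with its $\partial_\tau$ component multiplied by $4$, and call that component $v^\tau$. Then
\[
\ddot v-\tilde\Delta v+\Lambda^2v=\tfrac14\Lambda\rho^2\nabla v^\tau+O\big(e^{\Lambda\tau/2}(|R|+|R'|)\big).
\]
The energy $\mathcal E=\|\dot v\|_0^2+\|Dv\|_0^2+\Lambda^2\|v\|_0^2$ therefore satisfies
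\[
\dot{\mathcal E}\leq(\Lambda/4+C_2)\mathcal E+C_2e^{\Lambda\tau/2}\|R'\|_0\,\mathcal E^{1/2},
\]
with $C_2$ independent of $\Lambda$. Fix $\Lambda$ so that $3\Lambda/8-C_2/2\geq1$. Then $e^{-\Lambda\tau/2}\mathcal E^{1/2}$ decays at the rate of $R'$, so $\xi$ is negligible.

By \eqref{eq:gaugeeq}, $\ddot\mu+(\Lambda+2)\dot\mu$ now decays at the rate of a negligible field, and hence so does $\dot\mu$. The tensor $\Lie_{\mu\partial_\theta}\bg_0$ involves only $\dot\mu$. Thus $\Lie_\zeta\bg_0$ is negligible, and so is $h$.
\end{proof}

From now on $\Lambda$ is fixed as in proposition \ref{prop:model}.

\section{Proof of stability}\label{sec:proof}

\subsection{Stability for the reduced Einstein equations}
Given $(\gamma,\kappa)$ as in theorem \ref{thm:main}, set $g=-\rho^2\di\tau^2+\gamma$ at $\tau=0$. The time derivative of the spatial metric is determined by $\kappa$. The time derivatives of the lapse and shift are determined algebraically by the condition $V=0$, since $H(h)$ contains no time derivatives. The resulting data for $h=g-\bg$ have size $O(\epsilon)$ in $H^{N+1}_a\times H^N_a$.

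Let $D_\Sigma$ and $D_\Sph$ be the two parts of $D$, and put $\dd=(\partial_\tau,D_\Sigma,(\cosh\tau)^{-1}D_\Sph)$. After division by the coefficient of $\partial_\tau^2$, the reduced equations \eqref{eq:reduced} take the form
\begin{equation}\label{eq:system}
-\ddot h+\tilde\Delta h+(\cosh\tau)^{-2}\Delta_\sigma h+\Theta^{\mu\nu}(h)\dd_\mu\dd_\nu h=\mathcal Bh+\mathcal Q .
\end{equation}
Here $\Theta=O(h)$ and $\Theta^{\tau\tau}=0$. The term $\mathcal Bh$ is linear in $(h,\dd h,\mG h,\dd\mG h)$, and $\mathcal Q$ is a smooth function of the same quantities that vanishes to second order. All coefficients are bounded with all derivatives. This follows by writing $\bg=\rho^2(\rho^{-2}\bg)$, since $\di\ell$ and the connection coefficients of $\rho^{-2}\bg$ are bounded with all derivatives.

The operator $\mG$ is bounded on each $H^j_a$. The usual iteration therefore gives a unique local solution in $H^{N+1}_a\times H^N_a$. It can be continued as long as this norm is finite and $\|h\|_5$ is small. For small $\epsilon$ it exists on $[0,1]$, with norm $O(\epsilon)$.

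The constraint equations and $V|_{\tau=0}=0$ imply that $\partial_\tau V|_{\tau=0}=0$. By \eqref{eq:reduced} and the Bianchi identity, $\Box_gV+\Ric[g](V)=0$. This equation is local and homogeneous, whatever the form of the gauge source. Hence
\begin{equation}\label{eq:vacuum}
V=0\qquad\text{and}\qquad\Ric[g]=0
\end{equation}
on the interval of existence.

\begin{lemma}[Top-order estimate]\label{lem:top}
There is a $C_0\geq1$, independent of $N$, such that while $\|h\|_5$ is sufficiently small,
\[
\|h(\tau)\|_N\leq C_N\,\epsilon\,\exp\Big(C_0\tau+C_N\int_0^\tau\|h(\tau')\|_5\,\di\tau'\Big).
\]
\end{lemma}

\begin{proof}
For $j\leq N$, let $\mathcal E_j\sim\|\dd D^jh\|_0^2+\|D^jh\|_0^2$ be the standard energy of $D^jh$ for the operator on the left of \eqref{eq:system}. Apply $D^j$ to \eqref{eq:system} and pair the result with $\partial_\tau D^jh$ in $H^0_a$.

Consider first the linear terms. The derivatives of the weight and of $\cosh\tau$ contribute at most $C\mathcal E_j$, with $C$ independent of $j$. So do the local terms of $\mathcal B$ in which all $j$ derivatives fall on $h$. The metric $\tilde k+\sigma$ is a $\tau$-independent product with bounded curvature. Hence all commutators with the local linear terms have norm at most $C_j\sum_{i<j}\mathcal E_i^{1/2}$.

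The nonlocal terms involve $\mG_1$ and $\mG_2$, which commute with $\partial_\tau$ and $D_\Sph$. If all $j$ derivatives are along $\Sph^2$, lemma \ref{lem:korn} bounds these terms by $C\mathcal E_j^{1/2}$, with $C$ independent of $j$. If at least one is along $\Sigma$, the gain of one derivative in that lemma bounds them by $C_j\sum_{i<j}\mathcal E_i^{1/2}$.

By Moser's estimates, the nonlinear terms and their commutators have norm at most $C_N\|h\|_5\sum_{i\leq N}\mathcal E_i^{1/2}$. Altogether,
\[
\frac{\di}{\di\tau}\mathcal E_j^{1/2}\leq C\mathcal E_j^{1/2}+C_j\sum_{i<j}\mathcal E_i^{1/2}+C_N\|h\|_5\sum_{i\leq N}\mathcal E_i^{1/2}.
\]
Multiply by $\delta^j$ and sum over $j$. If $\delta=\delta(N)$ is small enough, the middle terms add at most $1$ to the growth rate. Gr\"onwall's inequality then bounds $\|h\|_{H^N_a}+\|\dot h\|_{H^N_a}$, with $C_0=C+1$. The higher time derivatives in $\|h\|_N$ are recovered from \eqref{eq:system} by the tame product estimates. This changes only the prefactor $C_N$.
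\end{proof}

\begin{theorem}[Stability for the reduced Einstein equations]\label{thm:reduced}
If $N$ is sufficiently large and $\epsilon$ is sufficiently small, the solution exists for all $\tau\geq0$, and $\|h(\tau)\|_5\lesssim\epsilon e^{-c\tau/2}$.
\end{theorem}

\begin{proof}
Let $C_0$ be as in lemma \ref{lem:top}, and let $N_0$ be as in proposition \ref{prop:model}. Fix $N\geq N_0+2$ such that $(5/N)(C_0+1)\leq c/4$. Let $M$ be a large constant, and suppose that on $[0,T]$, with $T\geq1$,
\begin{equation}\label{eq:boot}
\|h(\tau)\|_0\leq M\epsilon e^{-3c\tau/4},\qquad\|h(\tau)\|_5\leq\epsilon^{1/2}e^{-c\tau/2}.
\end{equation}
These bounds hold for $T=1$ if $M$ is large and $\epsilon$ is small. Below, $C$ does not depend on $M$, $T$ or $\epsilon$.

By lemma \ref{lem:top}, $\|h(\tau)\|_N\leq C\epsilon e^{C_0\tau}$. The interpolation inequality \eqref{eq:interp} then gives
\begin{equation}\label{eq:low}
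\|h(\tau)\|_5\leq CM^{1-5/N}\epsilon e^{-c\tau/2}.
\end{equation}
For small $\epsilon$ this improves the second bound in \eqref{eq:boot}.

Fix a point of $\Sph^2$ and an orthonormal basis of its tangent space. The components of $h$ at this point define a $y$-independent perturbation of $\bg_0$. We compare the covariant derivatives of $\rho^{-2}\bg$ and $\rho^{-2}\bg_0$, acting on components. They agree in the $\tau$ and $\Sigma$ directions. In the remaining directions, the first is $(\cosh\tau)^{-1}D_\Sph$ plus $\tanh\tau$ times a constant boost generator. The second is the same boost generator with coefficient $1$.

Hence the linearised Ricci and gauge operators of $\bg$ differ from their model versions by operators of order at most two in $(\partial_\tau,D)$, with coefficients $O(e^{-\tau})$. The source $H$ is the same in both cases. By \eqref{eq:vacuum}, the fields $F$ and $G$ of proposition \ref{prop:model} consist of these differences and of terms at least quadratic in $h$. Sobolev embedding on $\Sph^2$ gives, uniformly in the chosen point,
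\[
\|F(\tau)\|_0+\|G(\tau)\|_0\leq C\big(e^{-\tau}+\|h(\tau)\|_5\big)\|h(\tau)\|_5\leq CM^{1-5/N}\epsilon e^{-c\tau}.
\]
It also bounds the norm $\|\cdot\|_{N_0}$ of the restricted field by $C\epsilon e^{C_0\tau}$.

Apply proposition \ref{prop:model} to $h/(CM^{1-5/N}\epsilon)$ at each point of $\Sph^2$, and integrate over $\Sph^2$. This yields
\[
\|h(\tau)\|_0\leq CM^{1-5/N}\epsilon e^{-3c\tau/4}.
\]
Choose $M$ so that $CM^{-5/N}\leq\frac12$, and then choose $\epsilon$ small. Both bounds in \eqref{eq:boot} are improved. By continuity the solution is global, and \eqref{eq:low} holds for all $\tau\geq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Theorem \ref{thm:reduced} and \eqref{eq:vacuum} give a vacuum metric $g$ on $[0,\infty)\times\Sigma\times\Sph^2$ with the prescribed data. Sobolev embedding gives \eqref{eq:decay}, with $c_0=c/2$.

Parametrise a causal curve by $\tau$. Its velocity is bounded with respect to the complete metric $\tilde k+\sigma$. Thus an inextendible causal curve meets every level set of $\tau$, and these level sets are Cauchy surfaces.

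Now let the curve be a future-directed causal geodesic, with affine parameter $\lambda$ and affine tangent $U$. Put $\mathsf E=-g(U,\partial_\tau)$. By \eqref{eq:decay},
\[
\mathsf E=\big(1+O(\epsilon)\big)\rho^2\frac{\di\tau}{\di\lambda}.
\]
Let $\varpi$ be the length of the $\Sph^2$ part of the $\tau$-velocity, measured with $\cosh^2\tau\,\sigma$. Since $\di\mathsf E/\di\lambda=-\frac12(\Lie_{\partial_\tau}g)(U,U)$, we have
\begin{equation}\label{eq:E}
\frac{\di}{\di\tau}\log\mathsf E=-\big(1+O(\epsilon)\big)\varpi^2\tanh\tau+O(\epsilon e^{-c_0\tau}).
\end{equation}
So $\mathsf E$ is bounded above, and $\di\lambda/\di\tau\gtrsim\rho^2/\mathsf E$ is bounded below. Since $\tau\to\infty$ along the geodesic, it is future complete. A future timelike geodesically complete development has no proper future extension, so this development is maximal. \qed

\subsection{Proof of Theorem \ref{thm:scri}}
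Constants in this proof do not depend on $X$. By \eqref{eq:decay}, every causal curve satisfies
\begin{equation}\label{eq:speed}
\dot x^2+\varpi^2\leq1+C\epsilon e^{-c_0\tau}.
\end{equation}
Conversely, radial curves with $\dot x=-1+C\epsilon e^{-c_0\tau}$ are timelike. Following such a curve to the past shows that the closure of the future domain of dependence of $B_X$ lies in $\{x+\tau\leq X+C\}$.

Consider a generator of the future boundary of this domain. It starts at $(\tau,x)=(0,X)$, and \eqref{eq:speed} gives $1+\dot x\geq-C\epsilon e^{-c_0\tau}$. Along the whole generator, therefore,
\[
|x+\tau-X|\leq C,\qquad\int|1+\dot x|\,\di\tau\leq C .
\]
By \eqref{eq:speed} again, $\varpi^2\leq2|1+\dot x|+C\epsilon e^{-c_0\tau}$, so $\int\varpi^2\di\tau\leq C$. Equation \eqref{eq:E} then shows that $\mathsf E$ remains comparable to its initial value. With our normalisation that value is $\cosh X$. Hence
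\[
\frac{\di\lambda}{\di\tau}\lesssim\frac{\rho^2}{\mathsf E}\lesssim e^{X-2\tau}.
\]

In $J^+(B_{X_0})$ we have $x\leq\tau+X_0+C$, so the generator can lie there only for $\tau\geq(X-X_0)/2-C$. The affine length of that part of the generator is at most
\[
C\int_{(X-X_0)/2-C}^\infty e^{X-2\tau}\,\di\tau\leq Ce^{X_0},
\]
which does not depend on $X$. \qed

\begin{thebibliography}{99}

\bibitem{AFHS} O. Aharony, M. Fabinger, G. T. Horowitz and E. Silverstein, \emph{Clean time-dependent string backgrounds from bubble baths}, JHEP 07 (2002), 007.

\bibitem{ABWY} L. Andersson, P. Blue, Z. Wyatt and S.-T. Yau, \emph{Global stability of spacetimes with supersymmetric compactifications}, Anal. PDE 16 (2023), 2079--2107.

\bibitem{Bachelot} A. Bachelot, \emph{Waves in the Witten bubble of nothing and the Hawking wormhole}, Comm. Math. Phys. 351 (2017), 599--651.

\bibitem{BH} D. Brill and G. T. Horowitz, \emph{Negative energy in string theory}, Phys. Lett. B 262 (1991), 437--443.

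\bibitem{Christodoulou} D. Christodoulou, \emph{On the global initial value problem and the issue of singularities}, Class. Quantum Grav. 16 (1999), A23--A35.

\bibitem{CJ} S. Corley and T. Jacobson, \emph{Collapse of Kaluza--Klein bubbles}, Phys. Rev. D 49 (1994), R6261.

\bibitem{Dai} X. Dai, \emph{A positive mass theorem for spaces with asymptotic SUSY compactification}, Comm. Math. Phys. 244 (2004), 335--345.

\bibitem{DT} M. R. Douglas and G. Torroba, \emph{Kinetic terms in warped compactifications}, JHEP 05 (2009), 013.

\bibitem{Gautam} O. Gautam, \emph{Semilinear wave equations on the Witten bubble spacetime}, arXiv:2609.06609.

\bibitem{HV} P. Hintz and A. Vasy, \emph{Stability of the expanding region of Kerr--de Sitter spacetimes and smoothness at the conformal boundary}, preprint (2024).

\bibitem{HSW} C. Huneau, A. Stingo and Z. Wyatt, \emph{The global stability of the Kaluza--Klein spacetime}, arXiv:2307.15267.

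\bibitem{KI} H. Kodama and A. Ishibashi, \emph{A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Prog. Theor. Phys. 110 (2003), 701--722.

\bibitem{LS} L. Lindblom and B. Szil\'agyi, \emph{An improved gauge driver for the generalized harmonic Einstein system}, Phys. Rev. D 80 (2009), 084019.

\bibitem{Penrose} R. Penrose, \emph{On the instability of extra space dimensions}, in The Future of Theoretical Physics and Cosmology, Cambridge University Press, 2003, 185--201.

\bibitem{Ringstrom} H. Ringstr\"om, \emph{Future stability of the Einstein-non-linear scalar field system}, Invent. Math. 173 (2008), 123--208.

\bibitem{RS} I. Rodnianski and J. Speck, \emph{On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data}, J. Eur. Math. Soc. 24 (2022), 167--263.

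\bibitem{SL} O. Sarbach and L. Lehner, \emph{No naked singularities in homogeneous, spherically symmetric bubble spacetimes?}, Phys. Rev. D 69 (2004), 021901.

\bibitem{Witten} E. Witten, \emph{Instability of the Kaluza--Klein vacuum}, Nucl. Phys. B 195 (1982), 481--492.

\end{thebibliography}

\end{document}
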